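\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\hat d}
\newcommand{\claim}[1]{\par\medskip\noindent{\bf Claim #1.}}

\begin{document}

\title{Groups with coarse embeddings into hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hyperbolic group, coarse embedding, Morse geodesic, torsion group}

\begin{abstract}
We give a necessary and sufficient condition for a graph of bounded degree to coarsely embed into a hyperbolic group: it must admit a ``proper polynomial height''. We also show that a finitely generated group with such an embedding is virtually nilpotent or contains a stable tree. The algebraic counterpart of this alternative is false, since a single hyperbolic group coarsely contains continuum many infinite finitely generated torsion groups. This answers a question of Tessera.
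\end{abstract}

\maketitle

\section{Introduction}

Which finitely generated groups coarsely embed into a hyperbolic group? Subgroups of hyperbolic groups do, and so do virtually nilpotent groups. Both are special cases of subgroups of groups that are hyperbolic relative to virtually nilpotent subgroups, all of which embed by \cite{DY}.

In the other direction, Hume and Sisto \cite{HS} proved that a graph with exponentially many fat bigons has no coarse embedding into a hyperbolic graph of bounded degree. This excludes groups of exponential growth and linear divergence. Tessera \cite{Te}, building on work of Le Coz and Gournay \cite{LG}, then proved that an amenable group with such an embedding is virtually nilpotent. Separation and Poincar\'e profiles \cite{BST,HMT} give further obstructions. All of these results provide necessary conditions. Our main theorem provides one that is also sufficient.

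\begin{thm}\label{thm:main}
For a connected graph $X$ of bounded degree, the following are equivalent.
\begin{enumerate}
\item $X$ coarsely embeds into a hyperbolic graph of bounded degree.
\item $X$ coarsely embeds into a hyperbolic group.
\item $X$ admits a proper polynomial height.
\end{enumerate}
The group in (2) can be chosen to depend only on the exponent of the height. The equivalence also holds with regular maps in (1) and (2) and without the word ``proper'' in (3).
\end{thm}

Heights are defined in \S\ref{sec:heights}. Roughly, a height $h$ gives each vertex $v$ the size $2^{-h(v)}$, and it is polynomial if the vertices of any one size have polynomial growth in the rescaled metric. For constant $h$ this is just polynomial growth, and the theorem then follows from the known embeddings of such graphs into Euclidean space \cite{KL,BY}.

For groups, we can replace the hypotheses of exponential growth and linear divergence in \cite{HS} by much weaker ones. By a \emph{stable tree} we mean a quasi-isometrically embedded infinite binary tree which is Morse, in the sense that quasi-geodesics with endpoints on it stay close to it (compare \cite{DT}).

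\begin{thm}\label{thm:tree}
Let $G$ be a finitely generated group that coarsely embeds into a hyperbolic graph of bounded degree. Then either $G$ is virtually nilpotent, or it contains a stable tree. In the second case $G$ has uncountably many pairwise divergent Morse rays, and a bi-infinite Morse geodesic.
\end{thm}

The amenable case is Tessera's theorem, which we use. The new case is the non-amenable one.

For subgroups of the relatively hyperbolic groups above, the stable tree can be taken to be a free subgroup. One would therefore like to strengthen the second alternative to ``$G$ is acylindrically hyperbolic'', or at least to ``$G$ has a Morse element''. We use Theorem \ref{thm:main} to show that this is impossible.

\begin{thm}\label{thm:torsion}
There is a hyperbolic group into which continuum many pairwise non-isomorphic infinite $2$--generated torsion groups coarsely embed.
\end{thm}

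The groups are the familiar direct limits obtained by killing a large power of each element of a free group in turn \cite{Ol,De}. Lacunary hyperbolic torsion groups were already known to be able to have cut points in all asymptotic cones \cite{OOS}; what is new is the embedding.

Tessera \cite[\S1]{Te} asked whether a group that coarsely embeds into real hyperbolic space must be commensurable to a subgroup of a group hyperbolic relative to subgroups of polynomial growth. He expected a negative answer, and we can now confirm it.

\begin{cor}
The groups of Theorem \ref{thm:torsion} give a negative answer to this question. They are non-amenable and have finite asymptotic dimension.
\end{cor}

\begin{proof}
They coarsely embed into some $\HH^n$ by \cite{BS}, so they have finite asymptotic dimension. A finitely generated virtually nilpotent torsion group is finite, so they are non-amenable by \cite{Te}. Finally, a torsion subgroup of a relatively hyperbolic group is finite or parabolic \cite{Tu}, so a finitely generated one is finite when the peripheral subgroups have polynomial growth.
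\end{proof}

Hume and Sisto \cite[Question 1.5]{HS} asked which small cancellation groups coarsely embed into hyperbolic groups, and which are subgroups of hyperbolic groups. Theorem \ref{thm:limit}, from which Theorem \ref{thm:torsion} follows, shows that the two answers differ.

\begin{cor}
For suitable rapidly growing $N_k$, the $C'(\frac16)$ group $\langle a,b\mid (a^kb)^{N_k},\ k\geq1\rangle$ coarsely embeds into a hyperbolic group, but is not a subgroup of one.
\end{cor}

\begin{proof}
A piece contains at most one letter $b^{\pm1}$, so the presentation is $C'(\frac16)$ once all $N_k\geq12$. By the classical Greendlinger lemma, $a^kb$ has infinite order modulo the first $k-1$ relators. So Theorem \ref{thm:limit} applies with $v_k=a^kb$. In the limit $a^kb$ has order $N_k$, whereas hyperbolic groups have bounded torsion.
\end{proof}

Two problems remain open.

\begin{quest}
Is a finitely presented group that coarsely embeds into a hyperbolic group either virtually nilpotent or acylindrically hyperbolic?
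\end{quest}

\begin{quest}
Can the existence of a proper polynomial height on a $C'(\frac16)$ group be read off from its relators?
\end{quest}

\section{Heights}\label{sec:heights}

Graphs are connected, have bounded degree and carry the path metric. Logarithms are to base $2$. A Lipschitz map $f$ defined on the vertices of a graph is \emph{regular} if preimages of unit balls have bounded cardinality. It is a \emph{coarse embedding} if $d(f(x),f(y))\geq\rho(d(x,y))$ for some non-decreasing unbounded function $\rho$.

\begin{defn}
A \emph{height} on a graph $X$ is a Lipschitz function $h:VX\to\R$. Set
\[
\tau(x,y)=\inf_\alpha\sum_{v\in\alpha}2^{\max\{h(x),h(y)\}-h(v)},\qquad B_h(x,t)=\{y:\tau(x,y)\leq t\},
\]
where $\alpha$ ranges over paths from $x$ to $y$ and vertices are counted with multiplicity. The height is \emph{polynomial}, with \emph{exponent} $Q\geq1$, if there is $C$ such that $|B_h(x,t)|\leq Ct^Q$ for all $x$ and all $t\geq1$. It is \emph{proper} if for each $t$ the sets $B_h(x,t)$ have uniformly bounded diameter in $X$.
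\end{defn}

A related notion of growth for weighted unimodular random graphs is studied in \cite{Lee}. Note that $\tau(x,y)\leq t$ implies $|h(x)-h(y)|\leq\log t$.

We prove Theorem \ref{thm:main} in two lemmas, using the upper half-space model $\HH^{n+1}=\R^n\times(0,\infty)$.

\begin{lemma}\label{lem:nec}
If $X$ has a regular map to a hyperbolic graph of bounded degree, then it has a polynomial height. If the map is a coarse embedding, the height can be taken to be proper.
\end{lemma}

\begin{proof}
A hyperbolic graph of bounded degree quasi-isometrically embeds into some $\HH^{n+1}$ \cite{BS}. So we may assume that the map is $f(x)=(z(x),2^{-h(x)})\in\HH^{n+1}$. Since $f$ is Lipschitz, $h$ is a height, and there is $K$ with $|z(u)-z(v)|\leq K2^{-h(u)}$ for adjacent $u,v$. If $\tau(x,y)\leq t$, summing along paths gives $|z(x)-z(y)|\leq Kt\,2^{-h(x)}$. Hence $d(f(x),f(y))\leq K'(1+\log t)$. The preimage of a ball of radius $R$ has cardinality at most exponential in $R$. If $f$ is a coarse embedding, its diameter is also bounded in terms of $R$.
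\end{proof}

\begin{lemma}\label{lem:suff}
Let $h$ be a polynomial height on $X$ with exponent $Q$, and let $n=\lceil140Q+30\rceil$. Then there are a Lipschitz map $f:VX\to\HH^{n+1}$ and $c>0$ with $d(f(x),f(y))\geq c\log\tau(x,y)-1/c$ for all $x,y$.
\end{lemma}

The height supplies the vertical coordinate of $f$. The horizontal coordinate is a sum of random Lipschitz functions, one for each pair of scales, and the Lov\'asz local lemma lets it separate all pairs of vertices at once. The local lemma is used in this spirit in \cite{KL,NN,BY}, and we borrow the exponential shifts from \cite{MPX}.

\begin{proof}
Rounding $h$ changes $\tau$ by a factor of at most $2$, so assume that $h$ takes integer values. Let $r=2^{-h}$. For $x\neq y$ let $d_h(x,y)$ be the infimum of $\sum_{v\in\alpha}r(v)$ over paths from $x$ to $y$, and let $d_h(x,x)=0$. This is a metric, and $\tau(x,y)=d_h(x,y)/\min\{r(x),r(y)\}$ for $x\neq y$. We give $\R^n$ the sup norm. The constants $C_i$ below do not depend on vertices or scales.

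For $j\in\Z$ and $m\geq1$ set
\[
s_{j,m}=2^{m-j},\qquad U_{j,m}(x)=\{u:h(u)=j,\ d_h(x,u)\leq s_{j,m}\}.
\]
Any two points of $U_{j,m}(x)$ have $\tau\leq2^{m+1}$, so $|U_{j,m}(x)|\leq C_12^{mQ}$.

For each vertex $u$ and each $m\geq1$ take a random vector $\xi_{u,m}\in[0,1]^n$. All coordinates of all these vectors are independent, and those of $\xi_{u,m}$ are distributed as $\min\{1,E\}$ with $E$ exponential of rate $\lambda_m=(Q+1)m$. Define, coordinatewise,
\[
\varphi_{j,m}(x)=\max\Big(\{0\}\cup\{\xi_{u,m}-d_h(x,u)/s_{j,m}:u\in U_{j,m}(x)\}\Big).
\]
Other vertices of height $j$ would only contribute negative terms. So $\varphi_{j,m}$ is $(1/s_{j,m})$--Lipschitz for $d_h$, with values in $[0,1]^n$. Fix a vertex $x_0$ and set
\[
z(x)=\sum_{j,m}2^{m/4-j/2}\big(\varphi_{j,m}(x)-\varphi_{j,m}(x_0)\big),\qquad f(x)=\big(z(x),r(x)^{1/2}\big).
\]
If $D=d_h(x,y)>0$, the $(j,m)$ term of $z(x)-z(y)$ has norm at most
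\begin{equation}\label{eq:term}
D^{1/2}\,2^{-m/4}\min\{s_{j,m}/D,\ D/s_{j,m}\}^{1/2}.
\end{equation}
So the series converges and $|z(x)-z(y)|\leq C_2D^{1/2}$. For adjacent vertices $D$ is at most a constant times $r(x)$. Thus $f$ is Lipschitz for every value of the $\xi_{u,m}$.

Say that a pair $(x,y)$ has \emph{scale} $m$ if $h(x)\geq h(y)$ and $2^{m+1}<\tau(x,y)\leq2^{m+2}$. We consider only pairs of scale at least $m_0$, a large constant. For such a pair put $j=h(x)$ and $s=s_{j,m}$, so that $2s<d_h(x,y)\leq4s$. Let $Z_{xy}$ be the sum of those terms $(j',m')$ of $z(x)-z(y)$ for which
\[
m'\leq4m\quad\text{and}\quad2^{-2m}\leq s_{j',m'}/s\leq2^{2m}.
\]
By \eqref{eq:term}, the remaining terms add up to at most $C_32^{-j/2}$. Let $E_{xy}$ be the event $|Z_{xy}|<2^{m/8-j/2}$.

\claim{1} $\PP(E_{xy})\leq2^{-mn/10}$.

\begin{proof}[Proof of Claim 1]
Condition on all variables except the $\xi_{u,m}$ with $u\in U=U_{j,m}(x)$. Since $U$ is disjoint from $U_{j,m}(y)$, these variables affect $Z_{xy}$ only through $\varphi_{j,m}(x)$. So $E_{xy}$ requires each coordinate of $\varphi_{j,m}(x)$ to lie in a given interval of length $\eta=2^{1-m/8}$.

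Fix a coordinate. As $x\in U$, it equals the maximum of $\xi_{u,m}-d_h(x,u)/s$ over $u\in U$. Outside an event of probability $|U|e^{-\lambda_m}\leq C_12^{-m}$, we may replace the $\xi_{u,m}$ by the untruncated exponential variables. Given $a\geq0$, condition on the first $u$, in a fixed order, whose term is at least $a$. By lack of memory, this term exceeds $a+\eta$ with probability $e^{-\lambda_m\eta}$. So the maximum lies in $[a,a+\eta]$ with probability at most $\lambda_m\eta$. The coordinates are independent, and $\lambda_m\eta+C_12^{-m}\leq2^{-m/10}$ for $m\geq m_0$.
\end{proof}

\claim{2} An event of scale $m$ shares a variable with at most $C_4m2^{14Q\mu}$ events of scale $\mu$.

\begin{proof}[Proof of Claim 2]
The event $E_{xy}$ involves only variables $\xi_{u,m'}$ with $m'\leq4m$, and for each $m'$ it involves at most $2(4m+1)C_12^{m'Q}$ of them. For each of these, $d_h(x,u)\leq2^{2m+1}s$ and $r(u)\geq2^{-6m}s$. Hence $\tau(x,u)\leq2^{9m}$.

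It follows that a given variable $\xi_{u,m'}$ is involved in at most $C_52^{10Q\mu}$ events of scale $\mu$, and in none unless $m'\leq4\mu$. Now sum over $m'\leq4\mu$.
\end{proof}

Give an event $E$ of scale $m$ the weight $p_E=2^{-(14Q+1)m}$. If $m_0$ is large, Claim 2 shows that the events $E'$ sharing a variable with $E$ have total weight at most $m$. By Claim 1 and the choice of $n$,
\[
\PP(E)\leq p_E4^{-m}\leq p_E\prod_{E'}(1-p_{E'}).
\]
This is the hypothesis of the local lemma \cite[Lemma 5.1.1]{AS}, so any finitely many of the events can be avoided simultaneously. The events are open subsets of a compact product of cubes, so some choice of the $\xi_{u,m}$ avoids them all.

For this choice, every pair of scale $m\geq m_0$ satisfies $|z(x)-z(y)|\geq(2^{m/8}-C_3)r(x)^{1/2}$. On the other hand $|z(x)-z(y)|\leq r(x)^{1/2}e^{d(f(x),f(y))}$ by hyperbolic geometry. The lemma follows.
\end{proof}

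\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (2) implies (1), and (1) implies (3) by Lemma \ref{lem:nec}. The map of Lemma \ref{lem:suff} is regular, and it is a coarse embedding when $h$ is proper. Compose it with a quasi-isometry from $\HH^{n+1}$ to a uniform lattice, which exists by \cite{Bo}.
\end{proof}

\section{Groups with stable trees}

If $G$ is amenable, Theorem \ref{thm:tree} is \cite[Corollary 1.3]{Te}. Otherwise it follows from the next two lemmas, the second being applied to the tree and to its rays and lines.

\begin{lemma}\label{lem:walk}
Let $f$ be a regular map from a non-amenable finitely generated group $G$ to a hyperbolic graph $Y$. Then there is a Lipschitz map $\psi$ from the rooted binary tree to $G$ such that $f\psi$ is a quasi-isometric embedding.
\end{lemma}

The image of a random walk moves at linear speed with very high probability. We steer the walk so that it never slows down, using a potential function as in J.~Miller's work on subshifts \cite{Mi}, and show that enough freedom is left to branch.

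\begin{proof}
Let $K\geq1$ bound the Lipschitz constant of $f$ and the size of its fibres, and let $\Delta\geq2$ bound the degrees in $Y$. By Kesten's theorem \cite{Ke}, there is $\theta<1$ such that simple random walk on $G$ is at any given vertex after $i$ steps with probability at most $\theta^i$. So its image is then in a given ball of radius $R$ with probability at most $K\Delta^{R+1}\theta^i$. Choose $c>0$ with $\theta\Delta^c<1$, and then $n$ with
\[
K\Delta(\theta\Delta^c)^n\leq\tfrac1{20}\quad\text{and}\quad\theta^{cn/(3K)}<\tfrac12.
\]
Let $X_i$ be the position of the walk at time $ni$. For $i<j$, call $[i,j]$ \emph{slow} if $d(f(X_i),f(X_j))\leq cn(j-i)$. Given $X_0,\dots,X_i$, this has probability at most $20^{i-j}$. For a possible trajectory $\gamma=(x_0,\dots,x_l)$ put
\[
\Phi(\gamma)=\sum_{i\leq l}\ \sum_{j>i,\ j\geq l}4^{j-l}\,\PP([i,j]\text{ is slow}\mid\gamma).
\]
Call $\gamma$ \emph{good} if $\Phi<1$ on all its initial segments. The terms with $i=l$ add up to at most $\frac14$, so $(x_0)$ is good. Moreover, the expected value of $\Phi$ after one more step is at most $\frac14\Phi(\gamma)+\frac14$. By Markov's inequality, a good trajectory remains good for $m$ more steps with probability at least $2^{-m}$.

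A good trajectory has no slow interval, since such an interval would contribute $1$ to $\Phi$ when it ends. So $f$ maps good trajectories to quasi-geodesics with uniform constants.

\claim{1} If $m$ is large, every good trajectory ending at $x$ has two good $m$--step extensions whose endpoints $x',x''$ satisfy $(f(x')\mid f(x''))_{f(x)}\leq cnm/2$.

\begin{proof}[Proof of Claim 1]
Take any good extension, ending at $x'$. Let $y$ be the point at distance $cnm/2$ from $f(x)$ on a geodesic to $f(x')$. Consider a good extension for which the Gromov product exceeds $cnm/2$. By the Morse lemma, one of its terms is mapped within $H$ of $y$, where $H$ does not depend on $m$. For large $m$, this term comes at least $cm/(3K)$ steps after $x$. The probability of this is at most $K\Delta^{H+1}\sum_{i\geq cm/(3K)}\theta^{ni}$, which is less than $2^{-m}$ for large $m$.
\end{proof}

Iterating the claim defines $\psi$. Let $u,u'$ descend from different children $w',w''$ of a vertex $w$, and take Gromov products of the images under $f\psi$, based at $f\psi(w)$. The products of $u$ with $w'$, and of $u'$ with $w''$, are at least $cnm$ minus a constant independent of $m$. The product of $w'$ with $w''$ is at most $cnm/2$. By hyperbolicity, for large $m$ the product of $u$ with $u'$ is at most $cnm/2$ plus a constant. Since descending paths map to uniform quasi-geodesics, $f\psi$ is a quasi-isometric embedding.
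\end{proof}

The next lemma is a form of the principle of pulling back stability \cite{ADT}.

\begin{lemma}
Let $f:X\to Y$ be a coarse embedding into a hyperbolic graph. Let $\psi$ be a Lipschitz map from a tree to $X$ such that $f\psi$ is a quasi-isometric embedding. Then $\psi$ is a quasi-isometric embedding, and its image $Z$ is Morse.
\end{lemma}

\begin{proof}
The first assertion holds because $f$ is Lipschitz. The set $f(Z)$ is quasi-convex. So there is $D$ such that, for all $r$, a ball of radius $r-D$ centred at distance at least $r$ from $f(Z)$ has closest-point projection to $f(Z)$ of diameter at most $D$.

Let $\beta$ be an edge path that is a $(\lambda,\lambda)$--quasi-geodesic, has both endpoints at distance $R$ from $Z$, and never comes closer to $Z$. Then $f(\beta)$ stays at distance at least $\rho(R)$ from $f(Z)$. For large $R$, its projection therefore has diameter at most a constant times $1+|\beta|/\rho(R)$. As $f$ is a quasi-isometric embedding on $Z$, the endpoints of $\beta$ are at distance at most $K'(R+|\beta|/\rho(R))$, with $K'$ independent of $R$. Choosing $R$ with $\rho(R)>2\lambda K'$ bounds $|\beta|$ in terms of $\lambda$. Hence quasi-geodesics with endpoints on $Z$ stay close to $Z$.
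\end{proof}

\section{Torsion groups with polynomial heights}

Let $G_0$ be the free group on $a,b$. Suppose that $G_{k-1}$ is a non-elementary hyperbolic quotient of $G_0$. Choose a word $v_k$ of infinite order in $G_{k-1}$, and let $E_k$ be the maximal virtually cyclic subgroup containing it. Choose $N_k$ so that $\langle v_k^{N_k}\rangle$ is normal in $E_k$; all multiples of a suitable integer have this property. Set
\[
G_k=G_{k-1}/\langle\!\langle v_k^{N_k}\rangle\!\rangle .
\]
For large $N_k$ this group is again non-elementary hyperbolic \cite{Ol,De}. Let $G$ be the direct limit of the $G_k$.

\begin{thm}\label{thm:limit}
There is an absolute constant $Q$ with the following property. If each $N_k$ is large enough in terms of the choices preceding it, then $G$ is infinite and admits a proper polynomial height with exponent $Q$.
\end{thm}

Here is the idea. On a tree, the distance from a root is a polynomial height. On $G$ it is not, because the far side of a long relator is exponentially small and acts as a shortcut. Instead we grow a subgraph at unit speed and, about $\log L$ steps after it touches a relator of length $L$, we complete that relator in a single step. The delay is long enough to pay for the new vertices, and short enough that the relator is no longer a shortcut. Relators of different lengths are completed on different timetables, so that they do not interfere with each other.

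\subsection{Reduced paths}

Let $\Gamma_k$ and $\Gamma$ be the Cayley graphs of $G_k$ and $G$. Put $L_k=N_k|v_k|$, let $M_k$ be the power of $2$ with $M_k\leq\log L_k<2M_k$, and put $L_0=M_0=1$.

When $k\geq1$ is fixed we write $L,M$ for $L_k,M_k$. We write $O(1)$ for a bound that depends only on the choices made before $N_k$, and $O(x)$ for $O(1)\cdot x$. For instance, $L_{k-1}=O(1)$. \emph{Near} means at distance $O(1)$, and a quasi-geodesic is \emph{uniform} if its constants are $O(1)$. For each $k$ only finitely many such bounds occur, and we take $N_k$ so large that $M$ is much larger than all of them. We also assume $M_k\geq10^6M_{k-1}$.

A \emph{$k$--line} is a path $A:\Z\to\Gamma_{k-1}$ labelled by $v_k^\infty$. Its image in $\Gamma_k$ or $\Gamma$ is a \emph{$k$--loop}. Let $g_A$ be the conjugate of $v_k^{N_k}$ with $g_AA(i)=A(i+L)$. Let $\pi_A(x)$ be the least $i$ that minimises $d(x,A(i))$. The \emph{span} along $A$ of a path from $x$ to $y$ is $|\pi_A(x)-\pi_A(y)|$. Two $k$--lines are \emph{parallel} if they are at finite Hausdorff distance.

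We use the following standard facts about the hyperbolic graph $\Gamma_{k-1}$; see \cite[III.H and III.$\Gamma$]{BH} for background.
\begin{itemize}
\item[(L1)] $\pi_A$ is $O(1)$--Lipschitz, and $\pi_A(g_Ax)=\pi_A(x)+L$.
\item[(L2)] Suppose a concatenation of at most eight uniform quasi-geodesics has span more than some $O(1)$ along $A$. Then it passes near $A(i)$ for every $i$ between the projections of its endpoints. A single uniform quasi-geodesic does so in order, up to $O(1)$, and stays near $A$ in between.
\item[(L3)] Parallel lines $A,B$ lie near each other, spans along them agree up to $O(1)$, and $g_A=g_B^{\pm1}$. If $A,B$ are not parallel, then $\pi_B(A)$ has diameter $O(1)$.
\end{itemize}

We need Greendlinger's lemma with an additive error.

\begin{lemma}\label{lem:green}
If distinct vertices $x,y$ of $\Gamma_{k-1}$ have the same image in $\Gamma_k$, then $|\pi_A(x)-\pi_A(y)|\geq L-O(1)$ for some $k$--line $A$.
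\end{lemma}

\begin{proof}
We recall \cite[Lemma 4.6]{OOS} in the form we need. Let $H$ be hyperbolic, let $\varepsilon$ be large compared with its hyperbolicity constant, and let $0<\mu\leq0.01$. Let $\mathcal R$ be a finite symmetrised set of geodesic words of length greater than $10^6\varepsilon/\mu$. An \emph{$\varepsilon$--piece} of $R\in\mathcal R$ is a prefix $U$ such that some $R'\in\mathcal R$ has a prefix equal in $H$ to $YUZ$, where $|Y|,|Z|\leq\varepsilon$ and $YRY^{-1}\neq R'$ in $H$. Assume that all $\varepsilon$--pieces of each $R$ are shorter than $\mu|R|$. Then a geodesic between distinct points that are identified in $H/\langle\!\langle\mathcal R\rangle\!\rangle$ passes within $\varepsilon$ of both ends of a path labelled by a subword of some $R\in\mathcal R$ of length more than $(1-23\mu)|R|$.

Let $w$ be a shortest word representing a conjugate of $v_k^{N_k}$ in $H=G_{k-1}$, and let $\mathcal R$ consist of the cyclic shifts of $w^{\pm1}$. These words are geodesic. A path labelled $w^\infty$ is a $|w|$--local geodesic, hence a uniform quasi-geodesic. It is invariant under some $g_A$, so it lies near $A$. By (L3), $\varepsilon$--pieces have length $O(1)$. We can therefore take $\mu=O(1)/|w|$. The conclusion is that $[x,y]$ passes near $A(i)$ and $A(i+L)$ for some $A$ and $i$, which proves the lemma.
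\end{proof}

\begin{defn}
A word is \emph{$k$--reduced} if it is freely reduced and, for $1\leq j\leq k$, every path in $\Gamma_{j-1}$ labelled by a subword of it has span at most $L_j-\sqrt{L_j}$ along every $j$--line. It is \emph{reduced} if it is $k$--reduced for all $k$. We apply these terms to paths through their labels. Two paths \emph{agree in $G_k$} if their labels are equal in $G_k$.
\end{defn}

\begin{lemma}\label{lem:reduced}\leavevmode
\begin{enumerate}
\item[(a)] A non-empty $k$--reduced word is non-trivial in $G_k$.
\item[(b)] A reduced path in $\Gamma$ agrees in $G_k$ with every path that has the same endpoints and length at most $L_{k+1}^{1/3}$.
\item[(c)] There is $c>0$, with $1/c=O(1)$, such that lifts of geodesics of $\Gamma_k$ have span at most $(1-4c)L$ along $k$--lines. In particular, geodesics of $\Gamma_k$ are $k$--reduced and geodesics of $\Gamma$ are reduced.
\item[(d)] Let $x,y\in\Gamma_{k-1}$ be near a $k$--line $A$, and let $\beta$ be a reduced path in $\Gamma$ joining their images. Then the lift of $\beta$ starting at $x$ ends in $\langle g_A\rangle y$.
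\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Lemma \ref{lem:green} at the first level at which the word is trivial.

(b) Suppose that the two paths first agree in $G_j$, with $j>k$. By Lemma \ref{lem:green}, their spans along some $j$--line add up to at least $L_j-O(1)$. But one span is at most $L_j-\sqrt{L_j}$ and the other is $O(L_j^{1/3})$.

(c) If the span is larger, (L2) gives a subpath of length at least $L/O(1)$ whose endpoints are at distance at most $4cL+O(1)$ in $\Gamma_k$. This is impossible for small $c$.

(d) Let $e$ be the endpoint of the lift. We may move $y$ by powers of $g_A$. Moving it within $L+O(1)$ of $x$ and using (b), we see that $e$ and $y$ have the same image in $\Gamma_k$. Now move $y$ so that $|\pi_A(e)-\pi_A(y)|\leq L/2$. If $e\neq y$, Lemma \ref{lem:green} gives a line $B$ with $|\pi_B(e)-\pi_B(y)|\geq L-O(1)$. It is not parallel to $A$, so $|\pi_B(x)-\pi_B(y)|=O(1)$. Thus the lift of $\beta$ has span at least $L-O(1)$ along $B$, a contradiction.
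\end{proof}

Taking the reduced path in (b) to be trivial shows that large balls of $\Gamma_k$ embed in $\Gamma$. Hence $G$ is infinite.

\begin{lemma}\label{lem:thin}\leavevmode
\begin{enumerate}
\item[(a)] Consider a polygon in $\Gamma_k$ with two, three or four $k$--reduced sides. Each vertex of a side is near another side, or near a $k$--loop that is near another side.
\item[(b)] $k$--reduced paths are quasi-geodesics in $\Gamma_k$, with constants depending only on the choices up to $N_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$; the graph $\Gamma_0$ is a tree. Thus $(k-1)$--reduced paths are uniform quasi-geodesics in $\Gamma_{k-1}$.

For (a) we remove relators from the polygon one at a time. At each step we have a closed path $\beta_1\sigma_1\cdots\beta_n\sigma_n$ in $\Gamma_k$, where the $\beta_i$ are subpaths of different original sides and the $\sigma_i$ are geodesics of length $O(1)$. Each $\sigma_i$ is an original corner, or lies near a $k$--loop that is near two different original sides. So a vertex of $\beta_i$ that is near any other piece of the closed path satisfies (a).

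Lift the closed path to $\Gamma_{k-1}$, starting at the beginning of $\beta_1$. If the lift is closed, we finish by hyperbolicity. Otherwise, Lemma \ref{lem:green} and (L2) give a line $A$ and a subpath $p$ of the lift with the following properties. Its endpoints $u,u'$ are near $A$, its span is $L\pm O(1)$, and the images of $u,u'$ in $\Gamma_k$ are at distance at most $D=O(1)$. Here $D$ does not depend on the lengths of the $\sigma_i$.

Each $\beta_i$ contributes at most $L-\sqrt L$ to the span of $p$. So at least two of them contribute at least $\sqrt L/4$, and these come near $A$. By hyperbolicity, every vertex of $p$ is near $A$ or near another piece of $p$. Hence the vertices of the $\beta_i$ that lie on $p$ satisfy (a).

Now delete $p$, together with the rest of any $\sigma_i$ containing $u$ or $u'$, and bridge the gap by a geodesic. If $u$ and $u'$ both lie on $\beta$'s, the new geodesic has length at most $D$. If not, a whole $\beta_i$ has been deleted and $n$ decreases. The latter happens at most three times, so the $\sigma_i$ never get longer than $15D$. The total length of the $\beta_i$ decreases at each step, so the process ends.

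For (b), apply (a) to the bigon formed by a $k$--reduced path and a geodesic. The path stays within $L+O(1)$ of the geodesic, and it is simple by Lemma \ref{lem:reduced}(a). So its length is at most a constant times that of the geodesic.
\end{proof}

\subsection{Growing the height}

The $k$--loops in $\Gamma$ are indexed by their starting points $g\in G$. We \emph{select} one for each left coset of the image of $E_k$. Then every $k$--line is parallel to a lift of a selected loop, and distinct selected loops have no parallel lifts.

Say that an integer $T\geq1$ has \emph{level} $k\geq1$ if it is an odd multiple of $M_k$. Times of level at least $k$ are multiples of $M_k$.

We define subgraphs $S_0\subseteq S_1^-\subseteq S_1\subseteq S_2^-\subseteq\cdots$ of $\Gamma$, called \emph{stages}. Write $\ell(x)$ for the first $T$ with $x\in S_T$, and $\ell(\Lambda)$ for the minimum of $\ell$ on a loop $\Lambda$. Let $S_0=\{1\}$, and obtain $S_T^-$ from $S_{T-1}$ by adding all edges that meet it. If $T$ has no level, let $S_T=S_T^-$. If $T$ has level $k$, obtain $S_T$ from $S_T^-$ by \emph{closing} every selected $k$--loop $\Lambda$ with
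\[
T-3M<\ell(\Lambda)\leq T-M.
\]
To close $\Lambda$, choose a lift $A$ and a vertex $q\in A$ over $S_{\ell(\Lambda)}$. Let $C$ be the component containing $q$ of the preimage of $S_T^-$ in $\Gamma_{k-1}$. Choose a shortest path $P$ from $C$ to $g_AC$, and add its image, the \emph{arc} of $\Lambda$. Each selected loop is closed exactly once, and its arc has length at most $L$. The function $\ell$ is $1$--Lipschitz.

We must show that this process never runs into itself. The argument is in the spirit of the attachment of missing relators in \cite{MW}, and of the windmills of \cite{DGO}.

Let $Y$ be a connected graph with an immersion into $\Gamma$. A \emph{$k$--sheet} of $Y$ is a component of the pullback to $Y$ of the covering $\Gamma_k\to\Gamma$. For $Y\subseteq\Gamma$ it is just a component of the preimage of $Y$. Sheets map to $\Gamma_k$ and are permuted by the deck group.

Call $Y$ \emph{$k$--taut} if geodesics in its $k$--sheets are $k$--reduced, and \emph{taut} if this holds for all $k$. Geodesics lift to geodesics in covering spaces. So geodesics in a taut graph are reduced, and by Lemma \ref{lem:reduced}(a) a taut graph embeds in $\Gamma$.

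\begin{prop}\label{prop:taut}
Every stage $Z$ has the following properties.
\begin{enumerate}
\item[(a)] $Z$ is taut. It is obtained from the previous stage by attaching pendant edges, or by attaching arcs along their ends, with no further identifications.
\item[(b)] Let $A$ be a lift of a selected $k$--loop that is not yet closed in $Z$. Then $\pi_A$ maps each $(k-1)$--sheet of $Z$ to a set of diameter at most $(1-3c)L$.
\item[(c)] Let $Z=S_T$, where $T$ has level $k$. Each arc added at time $T$ has length at least $L/O(1)$. It lies near its loop, and the loop lies near $Z$. Any reduced path in $S_T^-$ joining two different ends of these arcs has a vertex with $\ell\leq T-M/10$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume this for a stage $S$ and all earlier stages. Let $Y$ be the abstract graph obtained from $S$ by attaching either a pendant edge for each edge of $\Gamma\setminus S$ at each vertex of $S$, or the new arcs, as appropriate. The next stage is the image of $Y$, and it is $S_T^-$ or $S_T$ for some $T$.

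\claim{1} Let $T_0$ be a multiple of $M=M_k$. Let $Z$ be $Y$ or an earlier stage, lying between $S_{T_0}$ and $S_{T_0+M}^-$ in the sequence. Then each $(k-1)$--sheet of $Z$ contains exactly one $(k-1)$--sheet of $S_{T_0}$, and lies in its $O(M)$--neighbourhood.

\begin{proof}[Proof of Claim 1]
Only arcs of level less than $k$ are added in this period. So each vertex of a sheet of $Z$ is joined within that sheet, by a path of length $O(M)$, to a vertex over $S_{T_0}$. For equal or adjacent vertices, two such paths give a path of length $O(M)$ between vertices over $S_{T_0}$. A geodesic of $S_{T_0}$ joining their images is reduced, so it agrees with this path in $G_{k-1}$ by Lemma \ref{lem:reduced}(b). Hence the two vertices lie in the same sheet of $S_{T_0}$.
\end{proof}

\claim{2} If $Y$ is obtained by attaching arcs, then (c) holds for them. In all cases $Y\to\Gamma$ is an immersion.

\begin{proof}[Proof of Claim 2]
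For pendant edges there is nothing to prove. Let $T$ have level $k$, and let $A,q,C,P$ be as in the construction. Let $i_0$ and $i_1$ be the minimum and maximum of $\pi_A$ on $C$. By (b) for $S$, we have $i_1-i_0\leq(1-3c)L$. Applying (L2) to geodesics of $C$ starting at $q$ shows that $C$ comes near $A(i)$ for all $i\in[i_0,i_1]$.

The path $P$ passes near $A(i_1)$ and $A(i_0+L)$. Being shortest, it starts and ends near these points. This proves the assertions about lengths and nearness. The first and last edges of $P$ do not lie over $S=S_T^-$, so both ends of the arc have $\ell=T$.

Let $\beta$ be a reduced path in $S$ between two different ends. Suppose first that they belong to the same arc. Lift $\beta$ to $C$, starting at the initial vertex of $P$. By Lemma \ref{lem:reduced}(d), the lift ends at a $\langle g_A\rangle$--translate of the final vertex of $P$. The only such translate in $C$ is the one near $A(i_0)$. So the lift passes near $q$, where $\ell\leq T-M$.

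Suppose now that the ends belong to different arcs, and that $\ell>T-M/10$ on $\beta$. Lift $\beta$ to a path from $p$ to $p'$ in a sheet of $S$. There are non-parallel lines $A,A'$ near $p,p'$, and vertices $q\in A$ and $q'\in A'$ of this sheet that lie over $S_{T-M}$. Let $\gamma$ and $\gamma'$ be geodesics of the sheet from $q$ to $p$ and from $q'$ to $p'$. They lie near $A$ and $A'$ respectively. By Claim 1, $q$ and $q'$ are joined by a geodesic in a sheet of $S_{T-M}$.

We now have a quadrilateral of uniform quasi-geodesics in $\Gamma_{k-1}$. The side $\gamma$ has vertices with $\ell=T-M/4$ and $\ell=T-3M/4$. The only other side that these can be near is $\gamma'$. They are at distance at least $M/2$ from each other, contradicting (L3). This proves (c).

Applying (c) to trivial paths shows that different ends are attached at different vertices. So $Y\to\Gamma$ is an immersion.
\end{proof}

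\claim{3} If $Y$ is $(k-1)$--taut, then $Y$ satisfies (b) at level $k$.

\begin{proof}[Proof of Claim 3]
Let $\Lambda$ be the loop, and let $w(Z)$ be the supremum of the diameters of the projections to $A$ of the $(k-1)$--sheets of $Z$. Let $T_0$ be the largest multiple of $M$ not exceeding $T-4M$, or $0$ if $T<4M$. Since $\Lambda$ is not yet closed, $\ell(\Lambda)>T-3M$. So $S_{T_0}$ is a single vertex or is at distance more than $M$ from $\Lambda$. By (L2), $w(S_{T_0})=O(1)$.

The interval $(T_0,T]$ contains at most five multiples of $M$, and at most one of them has level greater than $k$. Between consecutive multiples, $w$ increases by $O(M)$, by Claim 1. It remains to consider a step from $Z^-$ to $Z$ in which arcs of level $j\geq k$ are attached.

Put $s=\min\{w(Z),(1-2c)L\}$; we may assume that $s$ is larger than the constant in (L2). Some sheet of $Z$ contains a geodesic $\gamma$ that stays near $A$ and has span $s\pm O(1)$. Its length is $O(L)$, and its subpaths have span less than $L$. Lemma \ref{lem:reduced}(d), applied to trivial paths, shows that $\gamma$ maps injectively to $\Gamma$.

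If $j=k$, the lifted arcs lie near lines that are not parallel to $A$. So $\gamma$ meets them in pieces of length $O(1)$. As the arcs are long, all of $\gamma$ except $O(1)$ at each end lies over $Z^-$. Hence $s\leq w(Z^-)+O(1)$.

If $j>k$, then by (c) both the arcs and the distances in $Z^-$ between their ends are longer than $\gamma$. So $\gamma$ consists of at most one path over $Z^-$ and one subpath of an arc. The arc lifts to a geodesic of $\Gamma_{j-1}$, hence to a geodesic of $\Gamma_k$. By Lemma \ref{lem:reduced}(c), $s\leq w(Z^-)+(1-4c)L+O(1)$.

Adding up, $s=w(Z)$ at each of these steps, and $w(Y)\leq(1-4c)L+O(M)\leq(1-3c)L$.
\end{proof}

\claim{4} If $Y$ is $(k-1)$--taut, then it is $k$--taut.

\begin{proof}[Proof of Claim 4]
We first show that a $(k-1)$--sheet $C$ of $Y$ whose projection to a $k$--line $A$ has diameter more than $(1-c)L$ is $g_A$--invariant. By (L3) we may assume that $A$ is a lift of a selected loop and that the diameter exceeds $(1-2c)L$. By Claim 3, this loop is closed in $Y$. Let $q\in A$ be as in the construction of its arc. The sheet through $q$ contains $g_Aq$, so it is $g_A$--invariant.

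The sheet $C$ contains a geodesic $\gamma$ near $A$ with span more than $(1-3c)L$. Suppose that a vertex of $\gamma$ lies over $S$. Join its image to the image of $q$ by a geodesic of $S$. By Lemma \ref{lem:reduced}(d), $C$ meets $\langle g_A\rangle q$, so $C$ is invariant.

Otherwise $\gamma$ lies in a lift of a single new arc. The level of this arc is at least $k$ because of its length, and at most $k$ by Lemma \ref{lem:reduced}(c). So the lifted arc runs near a $k$--line $A'$ parallel to $A$. Then $C$ is invariant under $g_{A'}=g_A^{\pm1}$.

Now let $\beta$ be a geodesic in a $k$--sheet. It lifts to a geodesic in a $(k-1)$--sheet $C$, so it is $(k-1)$--reduced. Suppose that a subpath has span more than $L-\sqrt L$ along $A$. Then $C$ is $g_A$--invariant, and the lift has vertices $u,u'$ near $A(i)$ and $A(i+\lfloor L-\sqrt L\rfloor)$ for some $i$. Their distance along $\beta$ is at least $L/O(1)$.

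However, $u$ and $g_A^{-1}u'$ are at distance $O(\sqrt L)$ in $\Gamma_{k-1}$. They are therefore at distance $O(\sqrt L)$ in $C$, by Lemma \ref{lem:thin}(b). Since $u'$ and $g_A^{-1}u'$ give the same vertex of the $k$--sheet, $\beta$ is not a geodesic. This contradiction proves the claim.
\end{proof}

By Claim 2, $Y$ is $0$--taut, so by Claim 4 it is taut. It therefore embeds in $\Gamma$ as the next stage, and all three assertions follow.
\end{proof}

Every $k$--loop lies near a selected one, which is closed less than $3M$ steps after it is first met. So Proposition \ref{prop:taut}(c) gives:
\begin{equation}\label{eq:osc}
\text{on the vertices near a $k$--loop, $\ell$ varies by at most $3M+O(1)$.}
\end{equation}

\subsection{Counting}

We show that $h=\ell/10$ is the required height. Let $\dd$ be the metric on $G$ in which edges have length $1$ and, for each $j\geq1$, one may jump between any two vertices of a $j$--loop at cost $M_j$.

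\begin{lemma}\label{lem:dhat}\leavevmode
\begin{enumerate}
\item[(a)] $\ell$ is $4$--Lipschitz for $\dd$, and $\dd$--balls of radius $R$ have at most $2^{5R+1}$ points. If $\dd(x,y)\leq R$, then $x$ and $y$ are joined by a path of length at most $2^{3R}$ on which $\ell\geq\ell(x)-4R$.
\item[(b)] Consider a polygon in $\Gamma$ with two to four reduced sides, whose label is trivial in $G_k$. Each vertex of a side is within $\dd$--distance $2M_k$ of another side.
\item[(c)] A geodesic $[x,y]$ of $\Gamma$ lies within $\dd$--distance $6\dd(x,y)$ of $x$.
\item[(d)] Let $0\leq T'\leq T$, and suppose that $(T',T]$ contains no time of level greater than $k$. Then each vertex of $S_T$ is within $\dd$--distance $2(T-T')+2M_k$ of $S_{T'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Lipschitz bound follows from \eqref{eq:osc}. At each vertex there are at most $L_j^2\leq2^{4M_j}$ jumps of level $j$. So the sum of $2^{-5\cdot\mathrm{cost}}$ over all edges and jumps at a vertex is at most $\frac12$, which gives the bound on balls. For the last assertion, replace each jump by a subpath of its loop.

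(b) This follows from Lemma \ref{lem:thin}(a).

(c) We use induction on $w=\dd(x,y)$. Let $k$ satisfy $M_k\leq w<M_{k+1}$. Split an optimal sequence of edges and jumps into a part of cost at most $w/2$, a single step, and another part of cost at most $w/2$. Geodesics for these three parts form with $[x,y]$ a quadrilateral of perimeter at most $2wL_k$. It is trivial in $G_k$ by Lemma \ref{lem:reduced}(b). So each vertex of $[x,y]$ is within $\dd$--distance $2w$ of one of the other sides.

Each of those sides starts within $\dd$--distance $w$ of $x$, and stays within $\dd$--distance $3w$ of its starting point. For the outer two this is the inductive hypothesis. For the middle one it holds because, by Lemma \ref{lem:reduced}(d), a geodesic with endpoints on a loop stays near that loop.

(d) Let $T'<\ell(y)\leq T$. Either $y$ has a neighbour with smaller $\ell$, or it lies on the arc of a $j$--loop $\Lambda$ with $j\leq k$. In the second case $y$ is within $\dd$--distance $2M_j$ of a vertex with $\ell=\ell(\Lambda)\leq\ell(y)-M_j$. Repeat until $S_{T'}$ is reached.
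\end{proof}

The \emph{weight} of a path $\alpha$ is $\sum_{v\in\alpha}2^{-\ell(v)/10}$. For integers $T,W$, call $x,y\in S_T$ \emph{$(T,W)$--linked} if they are joined by a path in $\Gamma$ of weight at most $2^{W-T/10}$. On such a path $\ell\geq T-10W$.

\begin{lemma}\label{lem:linked}
Let $k\geq1$ and $M_k\leq W\leq M_{k+1}/1000$. Let $x,y$ be $(T,W)$--linked, and let $\beta$ be a geodesic of $S_T$ joining them.
\begin{enumerate}
\item[(a)] $\beta$ has length at most $2^{13W}$, and $\ell\geq T-18W$ on $\beta$.
\item[(b)] If $(T-27W,T]$ contains no time of level greater than $k$, then $\dd(x,y)\leq700W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the paths from $x$ to $y$ that are no longer than the given linking path, let $\alpha$ have least weight.

\claim{1} $\alpha$ is reduced, and agrees with $\beta$ in $G_k$.

\begin{proof}[Proof of Claim 1]
Clearly $\alpha$ does not backtrack. Suppose that it is $(j-1)$--reduced but not $j$--reduced. By (L2), it has a subpath with at least $L_j/O(1)$ vertices, all near a $j$--loop, whose endpoints are joined near that loop by a path of length $\sqrt{L_j}+O(1)$. By \eqref{eq:osc}, the weights of vertices near the loop differ by a factor of at most $O(L_j^{0.3})$. So the second path is both shorter and lighter, a contradiction.

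Suppose next that $\alpha$ and $\beta$ first agree in $G_j$, with $j>k$. Both are reduced, so by Lemma \ref{lem:green} both have span at least $\sqrt{L_j}-O(1)$ along some $j$--line. As $\beta\subseteq S_T$ comes near the corresponding loop, $\ell\leq T+3M_j+O(1)$ near that loop. The path $\alpha$ has at least $\sqrt{L_j}/O(1)$ vertices there, so its weight is at least $L_j^{0.2}2^{-T/10}/O(1)$. This gives $W\geq M_j/6$, contrary to the hypothesis.
\end{proof}

By Lemma \ref{lem:dhat}(b), each vertex of $\beta$ is within $\dd$--distance $2W$ of a vertex of $\alpha$. Hence $\ell\geq T-18W$ on $\beta$. The relevant vertices of $\alpha$ have $\ell\leq T+8W$, so there are at most $2^{2W}$ of them. Since $\beta$ is simple, Lemma \ref{lem:dhat}(a) shows that it has at most $2^{13W}$ vertices. This proves (a).

For (b), put $T'=\max\{0,T-27W\}$. By Lemma \ref{lem:dhat}(d), there are $x',y'\in S_{T'}$ with $\dd(x,x'),\dd(y,y')\leq56W$. If $T'=0$ we are done. Otherwise, let $\beta'$ be a geodesic of $S_{T'}$ joining $x'$ to $y'$. The four points $x,y,y',x'$ span a geodesic quadrilateral of perimeter at most $2^{200W}\leq L_{k+1}^{1/3}$. By Lemma \ref{lem:reduced}(b), the quadrilateral with sides $\beta$, $[y,y']$, $\beta'$, $[x',x]$ is therefore trivial in $G_k$.

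Points within $\dd$--distance $2W$ of $\beta'$ have $\ell\leq T-19W$, so they are not on $\beta$. By Lemma \ref{lem:dhat}(b) and (c), each vertex of $\beta$ is within $\dd$--distance $2W+6\cdot56W=338W$ of $x$ or of $y$. As $\beta$ is connected, $\dd(x,y)\leq700W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Fix $x\in G$ and $t\geq1$. Let $W_0=\max\{M_1,\lceil2\log t\rceil+1\}$. Let $k$ be maximal with $M_k\leq10^6W_0$, and put $W=\max\{W_0,M_k\}$. Then
\[
M_k\leq W\leq M_{k+1}/10^6\quad\text{and}\quad W\leq10^6W_0.
\]
With $T=\lfloor\ell(x)+10\log t\rfloor$, every $y\in B_h(x,t)$ is $(T,W)$--linked to $x$. So $d(x,y)\leq2^{13W}$ by Lemma \ref{lem:linked}(a), and $h$ is proper.

It remains to show that $|B_h(x,t)|\leq2^{CW}$ for an absolute constant $C$. If $(T-27W,T]$ contains no time of level greater than $k$, this follows from Lemmas \ref{lem:linked}(b) and \ref{lem:dhat}(a).

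Otherwise the interval contains exactly one such time, $T_1$. By Lemma \ref{lem:dhat}(d), each $y\in B_h(x,t)$ is within $\dd$--distance $57W$ of a vertex $y_1$ that lies either in $S_{T_1-1}$ or in the interior of an arc added at time $T_1$. It suffices to count the vertices $y_1$. By Lemma \ref{lem:dhat}(a), any two of them are joined, via $x$, by a path of weight at most $2^{W_1-T/10}$, where $W_1=200W\leq M_{k+1}/1000$.

Those in $S_{T_1-1}$ are pairwise $(T_1-1,W_1)$--linked. No time of level greater than $k$ lies strictly between $T_1-M_{k+1}$ and $T_1$. So by Lemma \ref{lem:linked}(b) they lie in a $\dd$--ball of radius $700W_1$.

Those on arcs are pairwise $(T_1,W_1)$--linked. A geodesic of $S_{T_1}$ between two of them has length at most $2^{13W_1}$, and satisfies $\ell\geq T_1-18W_1>T_1-M_{k+1}/10$. By Proposition \ref{prop:taut}(c), it cannot pass through $S_{T_1}^-$ from one end of an arc to a different end. So it stays in one arc. These vertices therefore lie on a single arc, in a segment of length at most $2^{13W_1}$.

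This gives the required bound. Since $W\leq10^6(M_1+2\log t+2)$, the height is polynomial with an absolute exponent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Enumerate the words in $a,b$, and let $v_k$ be the first one of infinite order in $G_{k-1}$. No word is chosen twice, so every word has finite order in $G$. By Theorems \ref{thm:limit} and \ref{thm:main}, $G$ is infinite and coarsely embeds into a hyperbolic group that does not depend on the $N_k$.

At each step there are two admissible exponents $N$ and $N'$ with $(N|v_k|)^3\leq N'|v_k|$. The word $v_k^N$ is trivial in $G$ if we choose $N$. It is non-trivial if we choose $N'$, by Lemma \ref{lem:reduced}(b). So we obtain continuum many normal subgroups of $G_0$, and each isomorphism class of quotients accounts for only countably many of them.
\end{proof}

\begin{thebibliography}{HMT}

\bibitem[AS]{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

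\bibitem[ADT]{ADT} T. Aougab, M. G. Durham and S. J. Taylor, Pulling back stability with applications to $\mathrm{Out}(F_n)$ and relatively hyperbolic groups, \emph{J. Lond. Math. Soc.} 96 (2017).

\bibitem[BST]{BST} I. Benjamini, O. Schramm and \'A. Tim\'ar, On the separation profile of infinite graphs, \emph{Groups Geom. Dyn.} 6 (2012).

\bibitem[BY]{BY} A. Bernshteyn and J. Yu, Large-scale geometry of Borel graphs of polynomial growth, arXiv:2302.04727.

\bibitem[BS]{BS} M. Bonk and O. Schramm, Embeddings of Gromov hyperbolic spaces, \emph{Geom. Funct. Anal.} 10 (2000).

\bibitem[Bo]{Bo} A. Borel, Compact Clifford--Klein forms of symmetric spaces, \emph{Topology} 2 (1963).

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, \emph{Mem. Amer. Math. Soc.} 245 (2017).

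\bibitem[DY]{DY} F. Dahmani and A. Yaman, Bounded geometry in relatively hyperbolic groups, \emph{New York J. Math.} 11 (2005).

\bibitem[De]{De} T. Delzant, Sous-groupes distingu\'es et quotients des groupes hyperboliques, \emph{Duke Math. J.} 83 (1996).

\bibitem[DT]{DT} M. G. Durham and S. J. Taylor, Convex cocompactness and stability in mapping class groups, \emph{Algebr. Geom. Topol.} 15 (2015).

\bibitem[HMT]{HMT} D. Hume, J. M. Mackay and R. Tessera, Poincar\'e profiles of groups and spaces, \emph{Rev. Mat. Iberoam.} 36 (2020).

\bibitem[HS]{HS} D. Hume and A. Sisto, Groups with no coarse embeddings into hyperbolic groups, \emph{New York J. Math.} 23 (2017); arXiv:1702.03789.

\bibitem[Ke]{Ke} H. Kesten, Full Banach mean values on countable groups, \emph{Math. Scand.} 7 (1959).

\bibitem[KL]{KL} R. Krauthgamer and J. R. Lee, The intrinsic dimensionality of graphs, \emph{Combinatorica} 27 (2007).

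\bibitem[LG]{LG} C. Le Coz and A. Gournay, Separation profile, isoperimetry, growth and compression, \emph{Ann. Inst. Fourier} 73 (2023).

\bibitem[Le]{Lee} J. R. Lee, Conformal growth rates and spectral geometry on distributional limits of graphs, arXiv:1701.01598.

\bibitem[MW]{MW} J. P. McCammond and D. T. Wise, Coherence, local quasiconvexity, and the perimeter of 2-complexes, \emph{Geom. Funct. Anal.} 15 (2005).

\bibitem[MPX]{MPX} G. L. Miller, R. Peng and S. C. Xu, Parallel graph decompositions using random shifts, \emph{Proc. SPAA} (2013).

\bibitem[Mi]{Mi} J. S. Miller, Two notes on subshifts, \emph{Proc. Amer. Math. Soc.} 140 (2012).

\bibitem[NN]{NN} A. Naor and O. Neiman, Assouad's theorem with dimension independent of the snowflaking, \emph{Rev. Mat. Iberoam.} 28 (2012).

\bibitem[Ol]{Ol} A. Yu. Ol'shanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, \emph{Internat. J. Algebra Comput.} 3 (1993).

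\bibitem[OOS]{OOS} A. Yu. Ol'shanskii, D. V. Osin and M. V. Sapir, Lacunary hyperbolic groups, \emph{Geom. Topol.} 13 (2009); arXiv:math/0701365.

\bibitem[Te]{Te} R. Tessera, On coarse embeddings of amenable groups into hyperbolic graphs, arXiv:2010.07205.

\bibitem[Tu]{Tu} P. Tukia, Convergence groups and Gromov's metric hyperbolic spaces, \emph{New Zealand J. Math.} 23 (1994).

\end{thebibliography}

\end{document}
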